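\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\numberwithin{equation}{section}

\newcommand{\R}{{\bf R}}
\newcommand{\T}{{\bf T}}
\newcommand{\E}{{\bf E}}
\newcommand{\Prob}{{\bf P}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\ii}{{\rm i}}
\newcommand{\sgn}{\mathop{\rm sgn}}
\renewcommand{\ll}{\lesssim}

\newenvironment{procl}[1]{\medskip\par\noindent {\bf #1.} \it}{\par\medskip}

\title{Marcinkiewicz' inequality does not survive \\ the method of rotations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Introduction}

Fix $d\ge 2$. For $h\in C_c^\infty(\R^d)$ and a unit vector $\theta$, write
$$
H_\theta h(x)=\hbox{p.v.}\,\frac1\pi\int_\R h(x-t\theta)\,\frac{dt}{t}\,,
$$
and put $m_g(\lambda)=|\{|g|>\lambda\}|$. Working on each line parallel to $\theta$, one sees that $g=H_\theta h$ obeys Marcinkiewicz' inequality
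\begin{equation}\label{marc}
m_g(\lambda)\le C\left\{\frac1{\lambda^2}\int_0^\lambda s\,m_h(s)\,ds+\frac1\lambda\int_\lambda^\infty m_h(s)\,ds\right\},
\end{equation}
which contains both the $L^p$-inequality of M.~Riesz and Kolmogorov's weak type $(1,1)$ inequality
\begin{equation}\label{kolm}
\lambda\, m_g(\lambda)\le C\|h\|_1\,.
\end{equation}
Matsaev, Ostrovskii and Sodin \cite{MOS} traced (\ref{marc}), for real $h$, to one property of the function $f=g+\ii h$: its {\em logarithmic determinant}
$$
u_f(z)=\int\big[\log|1-zf(x)|+{\rm Re}\,(zf(x))\big]\,dx
$$
is non-negative.

The method of rotations of Calder\'on and Zygmund \cite{CZ2} carries one-dimensional estimates to $\R^d$ by averaging over $\theta$. If $\Omega\in L^1(S^{d-1})$ is odd, then
\begin{equation}\label{rot}
T_\Omega h(x):=\hbox{p.v.}\int_{\R^d}\frac{\Omega(y/|y|)}{|y|^d}\,h(x-y)\,dy
=\frac\pi2\int_{S^{d-1}}\Omega(\theta)\,H_\theta h(x)\,d\sigma(\theta)\,.
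\end{equation}
Similarly, for any $\Omega\in L^1(S^{d-1})$ the rough maximal function
$$
M_\Omega h(x)=\sup_{r>0}\frac1{r^d}\int_{|y|<r}|\Omega(y/|y|)\,h(x-y)|\,dy
$$
is majorized by an average of one-dimensional maximal functions. By Minkowski's inequality both operators are bounded in $L^p$, $1<p<\infty$. Neither (\ref{kolm}) nor the positivity of $u_f$ can be averaged in this way. This leaves a long-standing question: {\em are $T_\Omega$ and $M_\Omega$ of weak type $(1,1)$ whenever the method of rotations applies to them?} The same question is asked about $T_\Omega$ for $\Omega$ in the Hardy space $H^1(S^{d-1})$, where the $L^p$-bounds are due to Connett \cite{Connett} and to Ricci and Weiss \cite{RW}. For these problems see \cite[Chapter~II]{Stein}, \cite{GS}, \cite{SS} and \cite{Stefanov}.

The answer is known to be positive under various additional assumptions. For $\Omega\in L\log L$ it was given by Christ \cite{Christ}, Christ and Rubio de Francia \cite{CR}, Hofmann \cite{Hofmann} and Seeger \cite{Seeger}, in increasing generality; see also \cite{Tao}. R.~Fefferman \cite{Fefferman} used an entropy condition on $\Omega$, Hudson \cite{Hudson} treated $M_\Omega$ for monotone $\Omega$ on the circle, Sj\"ogren and Soria \cite{SS} considered radial functions $h$, and Stefanov \cite{Stefanov} treated special sums of $H^1$-atoms. For the Riesz transforms, the best known averages of the $H_\theta$, it was recently found that (\ref{kolm}) holds with a constant independent of $d$ \cite{OSS}, and even with the one-dimensional constant \cite{BHV}.

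We show that in general the answer is negative. This is so for odd integrable kernels, for kernels in $H^1$, and for the maximal function, in every dimension $d\ge2$.

The idea is as follows. Cover nearly all of the plane by disjoint grids of very different sizes, each made of thin, widely spaced strips of two directions. Put a mass equal to the area of each grid on its crossings. When averaged along the strips of either direction, this mass looks like twice the indicator function of those strips. Therefore,
\begin{itemize}
\item[$\bullet$] {\em two operators taken with weights $1/2$ can each act at full strength on its own half of the plane, while using the same mass.}
\end{itemize}
Now replace each of the two operators by a mean of two new ones, and repeat the construction inside the strips. The total mass does not change. Each repetition adds an independent term to the singular integral, and adds about $1/2$ to the maximal function.

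We carry this out on a torus of high dimension and pass to $\R^d$ by means of lacunary frequencies, a device familiar from Bourgain's work \cite{Bourgain}. Binary trees of functions with spectra in prescribed sectors were used by Karagulyan \cite{Karagulyan} to bound $\sup_j|H_{\theta_j}|$ from below in $L^2$. The additional difficulty here is that a single function of bounded $L^1$-norm has to serve all the directions at once.

\medskip
Throughout the paper:

\smallskip\par\noindent $A\ll B$ stands for $A\le CB$ with an absolute constant $C$, and $\ll_d$ allows $C$ to depend on $d$;

\smallskip\par\noindent $Q=(0,1)^d$, $\sigma$ is the surface measure on $S^{d-1}$, and a {\em cap} is the part of $S^{d-1}$ inside an open ball centered on $S^{d-1}$;

\smallskip\par\noindent $H^1(S^{d-1})$ is the space of $\ell^1$-sums of atoms, an {\em atom} being a function with zero mean which is supported in a cap $C$ and bounded by $1/\sigma(C)$;

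\smallskip\par\noindent $\ell(t)=\log\log(e^e+t)$, and, for $0\le a\le 1$, $L(\log\log L)^a$ is the Orlicz space with the Young function $t\,\ell(t)^a$ and the Luxemburg norm $\|\cdot\|_{(a)}$;

\smallskip\par\noindent $\T=\R/2\pi{\bf Z}$, and $\Prob$, $\E$ are the normalized Haar measure on a torus and the integral against it.

\section{Main results}

Denote by $T_\Omega^\varepsilon$ the first integral in (\ref{rot}) taken over $\{|y|>\varepsilon\}$.

\begin{procl}{Theorem 1}
Let $d\ge2$. There is an odd function $\Omega\in H^1(S^{d-1})$ such that $T_\Omega$ is not of weak type $(1,1)$. More precisely, $|T_\Omega h_k|\to\infty$ in measure on $Q$ for some real functions $h_k\in C_c^\infty(Q)$ with $\|h_k\|_1\le2$, and there is a non-negative $f\in L^1(Q)$ with
\begin{equation}\label{divT}
\limsup_{\varepsilon\to0}|T_\Omega^\varepsilon f(x)|=\infty\qquad\hbox{for a.e. } x\in Q\,.
\end{equation}
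Given $a,b\ge0$ with $a+b<1/2$, one can take $\Omega\in L(\log\log L)^a$ and $f\in L(\log\log L)^b$.
\end{procl}

The proof shows that such pairs $(\Omega,f)$ are generic in the sense of Baire. Adding up integer translates of $f$ with rapidly decreasing weights, one gets divergence almost everywhere in $\R^d$.

By \cite[Corollary~7]{MOS}, if $f\in L^2$ and $u_f\ge0$ on the real axis, then $\lambda m_f(\lambda)\ll\|{\rm Im}\,f\|_1$. So averaging destroys the positivity of the logarithmic determinant, and no constant factor restores it:

\begin{procl}{Corollary 1}
Let $\Omega$ be as in Theorem~1. Then (\ref{marc}) fails for $g=T_\Omega h$. For every $A>0$ there is a real $h\in C_c^\infty$ such that the logarithmic determinant of $T_\Omega h+\ii Ah$ is negative somewhere on the real axis.
\end{procl}

The second result concerns the maximal function.

\begin{procl}{Theorem 2}
Let $d\ge2$. There are non-negative functions $\Omega\in L^1(S^{d-1})$ and $f\in L^1(Q)$ such that
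\begin{equation}\label{divM}
\limsup_{r\to0}\frac1{r^d}\int_{|y|<r}\Omega(y/|y|)f(x-y)\,dy=\infty\qquad\hbox{for a.e. } x\in Q\,.
\end{equation}
In particular, $M_\Omega$ is not of weak type $(1,1)$. Given $a,b\ge0$ with $a+b<1$, one can take $\Omega\in L(\log\log L)^a$ and $f\in L(\log\log L)^b$.
\end{procl}

The same construction shows that Lebesgue's differentiation theorem may fail for the dilates of a fixed star-shaped set.

\begin{procl}{Corollary 2}
Let $d\ge2$. There are an open set $S\subset\R^d$ of finite volume, star-shaped with respect to the origin, and a non-negative $f\in L^1(Q)$, such that
$$
\limsup_{r\to0}\frac1{|rS|}\int_{rS}f(x-y)\,dy=\infty\qquad\hbox{for a.e. } x\in Q\,.
$$
\end{procl}

Both theorems have finite counterparts. Let $\|T\|_w$ be the least constant $C$ in (\ref{kolm}) for $g=Th$. For unit vectors $\theta_1,\dots,\theta_N$, put
$$
T_Nh=\frac1N\sum_{j=1}^NH_{\theta_j}h\,,\qquad
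M_Nh(x)=\sup_{r>0}\frac1N\sum_{j=1}^N\frac1r\int_0^r|h(x-t\theta_j)|\,dt\,.
$$
A lemma of Stein and N.~Weiss \cite{SW} says that if $\lambda m_{g_j}(\lambda)\le1$ for all $\lambda$ and $j$, then the mean $g$ of $g_1,\dots,g_N$ satisfies $\lambda m_g(\lambda)\ll\log(2N)$. Thus $\|T_N\|_w$ and $\|M_N\|_w$ are always $\ll\log(2N)$.

\begin{procl}{Theorem 3}
Let $d\ge2$, and let $N$ be a large power of two.

\noindent{\rm (i)} There are $N$ directions for which $\|T_N\|_w\gtrsim\sqrt{\log N}$.

\noindent{\rm (ii)} There are $N$ directions for which $\|M_N\|_w\gtrsim\log N$.
\end{procl}

The order in (ii) is the best possible. We do not know whether this is so in (i). Nor do we determine the exact size condition on $\Omega$: a gap remains between the classes in Theorems~1 and~2 and the sufficient condition $\Omega\in L\log L$.

\section{Auxiliary Lemmas}

Fix an integer $n\ge8$, and set
$$
\eta=n^{-2},\qquad R=n^3,\qquad c=\frac{2-\eta}{\eta}\,,\qquad P_0=1,\quad P_{l+1}=R(5P_l+4)\,.
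$$
Then $(1-\eta)^{2R}\le e^{-2n}\le\eta$ and $P_l\le(9R)^l$. Let $u$ be the indicator function of the arc $[-\pi\eta,\pi\eta]$ of $\T$, and let $\tilde u$ be its conjugate function. The function $\tilde u$ is odd, and by the theorems of Parseval and M.~Riesz
\begin{equation}\label{mom}
\E\,\tilde u^2=\eta(1-\eta)\,,\qquad \E\,\tilde u^4\ll\eta\,.
\end{equation}

\subsection{A function on a torus.}

For $0\le l\le n$ we define sets $I_l$ of {\em variables} and $J_l$ of {\em directions}. The set $I_0$ is empty, $J_0$ is a single point, and
$$
I_{l+1}=\{1,\dots,R\}\times\{0,1\}\times(\{*\}\cup I_l)\,,\qquad J_{l+1}=\{0,1\}\times J_l\,.
$$
So $|I_l|\le P_l$ and $|J_l|=2^l$. A point $\omega\in\T^{I_{l+1}}$ consists of $R$ {\em stages}. Stage $k$ has two {\em switches} $\omega_{k,s,*}\in\T$ and two {\em blocks} $\omega^{k,s}\in\T^{I_l}$, $s=0,1$.

Put $F_0=1$. Given the function $F_l$ on $\T^{I_l}$, write
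$$
u_k^s=u(\omega_{k,s,*}),\quad \tilde u_k^s=\tilde u(\omega_{k,s,*}),\quad G_k^s=F_l(\omega^{k,s}),\quad
\Pi_k=\prod_{k'<k}(1-u_{k'}^0)(1-u_{k'}^1),
$$
and define
\begin{equation}\label{F}
F_{l+1}=\Pi_{R+1}+c\sum_{k=1}^R\Pi_k\,u_k^0u_k^1\,G_k^0G_k^1=1+\sum_{k=1}^R\Pi_k\Delta_k\,,
\end{equation}
where
$$
\Delta_k=(1-u_k^0)(1-u_k^1)+c\,u_k^0u_k^1G_k^0G_k^1-1\,.
$$
In the picture given in the introduction, the sets $\{\Pi_ku_k^s=1\}$, $s=0,1$, are the two families of strips of the $k$-th size.

Call $\omega\in\T^{I_{l+1}}$ {\em regular} if $\Pi_k=1$, $u_k^s=1$ and $u_k^{1-s}=0$ for some pair $(k,s)$. This pair is then unique, and we put $\omega^\sharp=\omega^{k,s}$. For the other points put $\omega^\sharp=\omega^{1,0}$. Let $\Gamma_0$ be the one-point space $\T^{I_0}$, and let $\Gamma_{l+1}$ be the set of regular $\omega$ with $\omega^\sharp\in\Gamma_l$.

\begin{procl}{Lemma 1}
The point $\omega^\sharp$ is uniformly distributed and is independent of the switches of $\omega$. Further, $0\le F_l\le c^{2^l}$, $\E F_l=1$, $F_l=0$ on $\Gamma_l$ for $l\ge1$, and $\Prob(\Gamma_n)\ge1-2/n$.
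\end{procl}

\noindent{\em Proof:} The switches alone decide which block is taken for $\omega^\sharp$, and the blocks are independent of the switches. This gives the first assertion.

The terms of the first expression in (\ref{F}) are non-negative and have disjoint supports. Hence $c\|F_{l+1}\|_\infty\le(c\|F_l\|_\infty)^2$, which gives the upper bound. All these terms vanish at regular points. If $\E F_l=1$, then $\E\Delta_k=(1-\eta)^2+c\eta^2-1=0$, and so $\E F_{l+1}=1$. Finally, the set of points which are not regular has measure
$$
(1-\eta)^{2R}+\eta^2\sum_{k=1}^R(1-\eta)^{2(k-1)}\le2\eta\,,
$$
whence $\Prob(\Gamma_n)\ge(1-2\eta)^n\ge1-2/n$. $\Box$

\subsection{Schedules.}

Each direction will meet the variables in its own order. A {\em schedule} is a sequence of maps $e=e_l:I_l\times J_l\to\{1,\dots,P_l\}$, $l\le n$, each injective in its first argument, with the following property. For $(s,j)\in J_{l+1}$, list the variables in the order of increasing $e(\,\cdot\,,(s,j))$. Then the stages come one after another, $k=1,\dots,R$, and stage $k$ is listed as follows:
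\begin{itemize}\itemsep0pt
\item[1.] the switch $(k,s,*)$;
\item[2.] the variables $(k,s,i)$, $i\in I_l$, in the order of increasing $e(i,j)$;
\item[3.] the switch $(k,1-s,*)$;
\item[4.] the variables $(k,1-s,i)$, $i\in I_l$, in any order.
\end{itemize}
Write $s'=1-s$ and omit the index $k$. Since $c\eta=2-\eta$, expanding the brackets gives
\begin{equation}\label{split}
\begin{split}
\Delta=(u^s-\eta)&+(2-\eta)\,u^s\,(G^s-1)\\
&+(c\,u^sG^s-1+u^s)\,(u^{s'}-\eta)+c\,u^sG^su^{s'}\,(G^{s'}-1)\,.
\end{split}
\end{equation}
In each of the four terms the last factor has mean zero. For the direction $(s,j)$, the variables of this factor come later than those of the preceding factors and those of $\Pi_k$.

For $j\in J_l$ and $m\in{\bf Z}^{I_l}\setminus\{0\}$, the {\em leading variable} $i_*=i_*(m,j)$ is the one with the largest $e(i,j)$ among the variables with $m_i\ne0$.

A {\em marking} is a sequence of maps $\mu:I_l\times J_l\to\{0,1\}$ such that
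\begin{equation}\label{mark}
\mu\big((k,0,*),(s,j)\big)=\mu\big((k,1,*),(s,j)\big)=1-s\,,\qquad
\mu\big((k,s,i),(s,j)\big)=\mu(i,j)\,.
\end{equation}
The remaining values are arbitrary. Let $\cH_j$ be the operator in $L^2(\T^{I_l})$ which annihilates constants and multiplies $\exp(\ii\, m\cdot\omega)$ by $-\ii\,\mu(i_*,j)\sgn m_{i_*}$. Put $\cH=2^{-l}\sum_{j\in J_l}\cH_j$. These operators are contractions. If $g_1$ is bounded, $\E g_2=0$, and the variables of $g_2$ come later, for the direction $j$, than those of $g_1$, then comparison of Fourier series shows that
\begin{equation}\label{rule}
\cH_j(g_1g_2)=g_1\,\cH_jg_2\,.
\end{equation}

\begin{procl}{Lemma 2}
For every schedule and every marking,
$$
\Prob\{|\cH F_n|\le\lambda\}\ll\lambda/\sqrt n\,,\qquad\lambda\ge1\,.
$$
\end{procl}

\noindent{\em Proof:} Let $l\ge1$, and apply (\ref{rule}) to the terms of (\ref{F}) and (\ref{split}). On $\Gamma_{l+1}$ we have $\Pi_ku_k^sG_k^s=0$ for all $k$ and $s$. Indeed, $\Pi_ku_k^s\ne0$ only for the pair $(k,s)$ which defines $\omega^\sharp$, and $F_l(\omega^\sharp)=0$ by Lemma~1. Therefore, almost everywhere on $\Gamma_{l+1}$,
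$$
\cH_{(s,j)}F_{l+1}=\sum_{k=1}^R\Pi_k\Big\{(1-s)\big[\tilde u_k^s-(1-u_k^s)\tilde u_k^{s'}\big]
+(2-\eta)\,u_k^s\,(\cH_jF_l)(\omega^{k,s})\Big\}.
$$
Averaging over $(s,j)$, we obtain, almost everywhere on $\Gamma_{l+1}$,
\begin{equation}\label{rec}
\cH F_{l+1}(\omega)=X(\omega)+(1-\eta/2)\,\cH F_l(\omega^\sharp)\,,
\end{equation}
where
$$
X=\sum_{k=1}^R\Pi_kV_k\,,\qquad V_k=\tfrac12\big[\tilde u_k^0-(1-u_k^0)\tilde u_k^1\big]\,.
$$

The function $X$ depends only on the switches. Changing the sign of both switches of stage $k$ changes the sign of $V_k$ and leaves the other $V$'s and all the $\Pi$'s unchanged. So the distribution of $X$ is not affected if its terms are given independent random signs. In particular, $\E X=0$. By (\ref{mom}),
$$
v:=\E V_k^2=\tfrac14\eta(1-\eta)(2-\eta)\,,\qquad \E V_k^4\ll\eta\,.
$$
Since $\E\Pi_k=(1-\eta)^{2(k-1)}$, we get
$$
\E X^2=v\sum_{k=1}^R\E\Pi_k=\tfrac14(1-\eta)\big(1-(1-\eta)^{2R}\big)\ge\tfrac18\,.
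$$
For $k'<k$ we have $\E(\Pi_kV_{k'}^2)\le(1-\eta)^{2(k-2)}v$. Hence, by Khinchin's inequality,
$$
\E X^4\le3\,\E\Big(\sum_k\Pi_kV_k^2\Big)^2
\ll\eta\sum_{k\ge1}(1-\eta)^{2(k-1)}+v^2\sum_{k\ge2}k(1-\eta)^{2(k-2)}\ll1\,.
$$

Now take $\omega_{[n]}\in\T^{I_n}$ and put $\omega_{[l]}=\omega_{[l+1]}^\sharp$. Iteration of (\ref{rec}) gives, almost everywhere on $\Gamma_n$,
$$
\cH F_n=\sum_{l=2}^n(1-\eta/2)^{n-l}X(\omega_{[l]})+(1-\eta/2)^{n-1}\,\cH F_1(\omega_{[1]})\,.
$$
By Lemma~1, the $n$ terms on the RHS are independent random variables on the whole torus $\T^{I_n}$. The coefficients lie in $[1/2,1]$. By the Berry--Esseen theorem, the sum over $l$ falls into any given interval of length $2\lambda$ with probability $\ll\lambda/\sqrt n$. Adding the last, independent, term preserves this bound. It remains to recall that $\Prob(\Gamma_n)\ge1-2/n$. $\Box$

\medskip
For the maximal function we need all the directions to keep the same clock. Call a schedule {\em synchronous} if for each $l<n$ there are integers $o_1,\dots,o_R$ such that, for all $k$, $s$, $i$ and $j$,
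\begin{equation}\label{sync}
\begin{gathered}
e\big((k,s,*),(s,j)\big)=o_k\,,\qquad e\big((k,s,i),(s,j)\big)=o_k+e(i,j)\,,\\
e\big((k,1-s,*),(s,j)\big)>o_k+P_l\,.
\end{gathered}
\end{equation}
Let $\cE_{j,t}$ denote integration over all the variables $i$ with $e(i,j)>t$, and let $\cE_t=2^{-l}\sum_{j\in J_l}\cE_{j,t}$. Here $t$ is an integer.

\begin{procl}{Lemma 3}
For a synchronous schedule, $\max\limits_{0\le t\le P_n}\cE_tF_n\ge n/2$ on $\Gamma_n$.
\end{procl}

\noindent{\em Proof:} Let $0\le t\le P_l$. By (\ref{F}), (\ref{split}) and (\ref{sync}),
\begin{multline*}
\cE_{(s,j),\,o_k+t}F_{l+1}=1+\sum_{k'<k}\Pi_{k'}\Delta_{k'}\\
+\Pi_k\Big[u_k^s-\eta+(2-\eta)u_k^s\big((\cE_{j,t}F_l)(\omega^{k,s})-1\big)\Big].
\end{multline*}
At the points where $\Pi_k=1$, the sum over $k'$ vanishes. There the RHS equals $1-\eta$ if $u_k^s=0$, and equals $(2-\eta)(\cE_{j,t}F_l)(\omega^{k,s})$ if $u_k^s=1$. At a regular point, with its own value of $k$, each of the two cases occurs for half of the directions. Thus
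$$
\cE_{o_k+t}F_{l+1}(\omega)=\frac{1-\eta}2+\Big(1-\frac\eta2\Big)\cE_tF_l(\omega^\sharp)\,.
$$
Let $z_l$ be the infimum of $\max_{0\le t\le P_l}\cE_tF_l$ over $\Gamma_l$. Then $z_0=1$ and $z_{l+1}\ge(1-\eta)(z_l+1/2)$. Consequently,
$$
z_n\ge(1-\eta)^n(1+n/2)\ge(1-1/n)(1+n/2)\ge n/2\,.\quad\Box
$$

\subsection{Passing to $\R^d$.}

From now on $F=F_n$, $I=I_n$, $J=J_n$ and $P=P_n$. Let $\Phi$ be the Fej\'er mean of $F$, of degree $D$ in each variable. Then $0\le\Phi\le c^{2^n}$ and $\E\Phi=1$, so the Fourier coefficients satisfy $|\hat\Phi(m)|\le1$.

The function $F$ depends on $\omega_i$ only through $u(\omega_i)$, and the Fej\'er mean of $u$ differs from $u$ by $O(D^{-1/2})$ in $L^2$. Taking the means one variable at a time, we get $\|F-\Phi\|_2\ll Pc^{2^n}D^{-1/2}$. So we can fix $D\ll(P^2c^{2^n})^2$ for which
\begin{equation}\label{approx}
\|F-\Phi\|_2\le1/P\,.
\end{equation}
Let $W=(2D+1)^P$; the polynomial $\Phi$ has at most $W$ terms. Fix a {\em transcendental} number $\Lambda$ between $(16dDW)^2$ and $2(16dDW)^2$. Since $P\le(9n^3)^n$,
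\begin{equation}\label{size}
\ell\big(c^{2^n}\big)+\ell\big(\Lambda^{dP}\big)\ll_d n\log n\,.
\end{equation}
We shall combine this with the following immediate property of the Luxemburg norm:
\begin{equation}\label{lux}
\|g\|_1\le\|g\|_{(a)}\le2\,\ell(\|g\|_\infty)^a\qquad\hbox{if }\ \|g\|_1\le2\,.
\end{equation}

Suppose that we are given a schedule, and vectors $\xi_i\in\R^d$, $i\in I$, which are linearly independent over the rationals. Write $\xi(m)=\sum_im_i\xi_i$ and $\iota(x)=(\xi_i\cdot x)_{i\in I}\in\T^I$. We say that a unit vector $\theta$ {\em fits} the direction $j\in J$ if
\begin{equation}\label{fit}
\tfrac14\Lambda^{e(i,j)}\le|\xi_i\cdot\theta|\le2\Lambda^{e(i,j)}\qquad\hbox{for all } i\in I\,.
\end{equation}
Let $w(\rho)$ be either of the two probability densities $1$ and $d\rho^{d-1}$ on $[0,1]$.

\begin{procl}{Lemma 4}
Let $\theta$ fit $j$. If $0<\max_i|m_i|\le D$, then $|\xi(m)\cdot\theta|\ge1$ and
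\begin{equation}\label{sign}
\sgn(\xi(m)\cdot\theta)=\sgn(m_{i_*})\,\sgn(\xi_{i_*}\cdot\theta)\,,\qquad i_*=i_*(m,j)\,.
\end{equation}
If $t\in\{0,\dots,P\}$ and $r=\Lambda^{-t-1/2}$, then, for all $x\in\R^d$,
\begin{equation}\label{aver}
\Big|\int_0^1\Phi(\iota(x-r\rho\theta))\,w(\rho)\,d\rho-(\cE_{j,t}\Phi)(\iota(x))\Big|\le1\,.
\end{equation}
\end{procl}

\noindent{\em Proof:} Let $e_*=e(i_*,j)$. The leading term of the sum $\sum_im_i\,\xi_i\cdot\theta$ has modulus between $\Lambda^{e_*}/4$ and $2D\Lambda^{e_*}$. The exponents $e(i,j)$ are distinct, so the moduli of the other terms add up to at most $4D\Lambda^{e_*-1}\le\Lambda^{e_*}/8$. This proves (\ref{sign}), and also
$$
1\le\tfrac18\Lambda^{e_*}\le|\xi(m)\cdot\theta|\le3D\Lambda^{e_*}\,.
$$

The integral in (\ref{aver}) multiplies the $m$-th term of $\Phi$ by $\hat w(r\,\xi(m)\cdot\theta)$, where $\hat w(\tau)=\int_0^1\exp(-\ii\tau\rho)w(\rho)\,d\rho$. The operator $\cE_{j,t}$ multiplies this term by $1$ if $e_*\le t$, and by $0$ otherwise. Since $|\hat w(\tau)-1|\le|\tau|$ and $|\hat w(\tau)|\le2d/|\tau|$, the two factors differ by at most $16dD\Lambda^{-1/2}\le1/W$. For $m=0$ both factors equal $1$. Summation over $m$ gives (\ref{aver}). $\Box$

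\medskip
Fix $\chi\in C_c^\infty(Q)$, $0\le\chi\le1$, which equals $1$ on a cube of volume $1-1/n$. Our test functions are
\begin{equation}\label{test}
h(x)=\chi(x)\,\Phi(\iota(Kx))\,,
\end{equation}
where $K$ is large.

\begin{procl}{Lemma 5}
We have $0\le h\le c^{2^n}$, and $\|h\|_1\le2$ for all large $K$. For every closed set $Z\subset\T^I$,
$$
\limsup_{K\to\infty}|\{x\in Q:\,\iota(Kx)\in Z\}|\le\Prob(Z)\,.
$$
\end{procl}

\noindent{\em Proof:} If $m\ne0$, then $\xi(m)\ne0$, and $\int_Q\exp(\ii K\xi(m)\cdot x)\,dx\to0$. So the distribution of $\iota(Kx)$, $x\in Q$, converges weakly to $\Prob$, and the lemma follows. $\Box$

\section{Proof of Theorem 1}

We first realize a marked schedule by a lacunary sequence of directions in a plane. Then we transfer Lemma~2 to $\R^d$ and apply Baire's theorem.

\subsection{Choice of the frequencies.}

By induction on $l$, we choose integers $\delta_j$ ($j\in J_l$) and $p_i<q_i$ ($i\in I_l$) in $[1,P_l]$. We require that the $\delta_j$ be distinct, the $p_i$ be distinct, the $q_i$ be distinct, and $q_i-\delta_j\ne p_i$ for all $i,j$. We also require that the formulas
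$$
e(i,j)=\max(p_i,\,q_i-\delta_j)\,,\qquad
\mu(i,j)=\begin{cases}1,& q_i-\delta_j>p_i\,,\\ 0,& q_i-\delta_j<p_i\,,\end{cases}
$$
define a schedule and a marking.

For $l=0$ take $\delta=1$. To pass from $l$ to $l+1$, put
$$
A=2P_l+2\,,\qquad B=4P_l+3\,,\qquad o_k=1+(k-1)(5P_l+4)\,,
$$
and $\delta_{(0,j)}=\delta_j$, $\delta_{(1,j)}=\delta_j+B$. The new values of $p$ and $q$, and the resulting values of $e$, are obtained by adding $o_k$ to the entries of the following table.
$$
\begin{array}{c|cc|cc}
\hbox{variable}&p&q&e(\,\cdot\,,(0,j))&e(\,\cdot\,,(1,j))\\ \hline
(k,0,*)&P_l+1&A&A-\delta_j&P_l+1\\
(k,0,i)&A+p_i&A+q_i&A+e(i,j)&A+p_i\\
(k,1,*)&0&B&B-\delta_j&0\\
(k,1,i)&p_i&B+q_i&B+q_i-\delta_j&e(i,j)
\end{array}
$$
For both switches, $q-p$ lies strictly between $\delta_{(0,j)}$ and $\delta_{(1,j)}$. For the variable $(k,s,i)$ and the direction $(s,j)$, the number $q-p-\delta$ keeps its old value. This gives (\ref{mark}). In the two remaining cases $q-p-\delta\ne0$, because $B>P_l$.

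All the entries lie in $[0,5P_l+3]$. So the stages follow one another, and the new numbers lie in $[1,P_{l+1}]$. In each column the values are distinct. Finally,
$$
A-\delta_j<A+e(i,j)\le3P_l+2<B-\delta_j<B+q_i-\delta_j
$$
and
$$
0<e(i,j)<P_l+1<A+p_i\,.
$$
These are the orders required of a schedule for $s=0$ and $s=1$. The induction is complete.

At the level $n$, put
$$
\xi_i=(\Lambda^{p_i},\Lambda^{q_i},0,\dots,0)\,,\qquad
\theta_j^\pm=\Big(\sqrt{1-\Lambda^{-2\delta_j}},\,\pm\Lambda^{-\delta_j},0,\dots,0\Big)\,.
$$
The $\xi_i$ are linearly independent over the rationals, since the $q_i$ are distinct and $\Lambda$ is transcendental. Let $C_j^\pm$ be the cap of radius $\frac12\Lambda^{-\delta_j}$ centered at $\theta_j^\pm$.

For $\theta\in C_j^\pm$, one of the two terms of $\xi_i\cdot\theta$ has modulus between $\frac12\Lambda^{e(i,j)}$ and $\frac32\Lambda^{e(i,j)}$, and the modulus of the other is at most $\frac32\Lambda^{e(i,j)-1}$. The second term is the larger one exactly when $\mu(i,j)=1$. Hence every $\theta\in C_j^\pm$ fits $j$, and
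\begin{equation}\label{pm}
\sgn(\xi_i\cdot\theta)=(\pm1)^{\mu(i,j)}\,,\qquad\theta\in C_j^\pm\,.
\end{equation}

\subsection{Lower bound for an average of Hilbert transforms.}

Let $\nu_j^\pm$ be arbitrary probability measures on $C_j^\pm$, and let
$$
\nu=2^{-n-1}\sum_{j\in J}(\nu_j^+-\nu_j^-)\,,\qquad H_\nu=\int H_\theta\,d\nu(\theta)\,.
$$
Fix $\lambda\ge n^{1/4}$. We claim that, for all large $K$, the function (\ref{test}) satisfies
\begin{equation}\label{keyT}
|\{x\in Q:\,|H_\nu h(x)|\le\lambda\}|\ll\lambda/\sqrt n\,.
\end{equation}

The operator $H_\nu$ has the Fourier multiplier $\mathfrak m(\xi)=-\ii\int\sgn(\xi\cdot\theta)\,d\nu(\theta)$, and $|\mathfrak m|\le1$. Let $0<\max|m_i|\le D$. By Lemma~4 and (\ref{pm}),
$$
\mathfrak m(K\xi(m)+\zeta)=-\ii\,2^{-n}\sum_{j\in J}\mu(i_*,j)\sgn m_{i_*}\qquad\hbox{for }|\zeta|<K\,,
$$
where $i_*=i_*(m,j)$. The RHS is the multiplier of $\cH$ at $m$. By Plancherel's theorem,
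$$
H_\nu h(x)=H_\nu\chi(x)+\chi(x)\,(\cH\Phi)(\iota(Kx))+o(1)\quad\hbox{in }L^2(\R^d)\,,\qquad K\to\infty\,.
$$
For large $K$, the first and the last terms together have $L^2$-norm at most $2$. By Chebyshev's inequality, Lemma~5 and (\ref{approx}), the upper limit of the LHS of (\ref{keyT}) is at most
$$
\frac1n+\frac4{\lambda^2}+\Prob\{|\cH\Phi|\le2\lambda\}
\le\frac1n+\frac5{\lambda^2}+\Prob\{|\cH F|\le3\lambda\}\,.
$$
Now (\ref{keyT}) follows from Lemma~2.

\subsection{The kernels $\Omega_n$.}

Choose $a'>a$, $b'>b$ and $\gamma\ge1/4$ with $a'+b'<\gamma<1/2$. Take $d\nu_j^\pm=\psi_j^\pm d\sigma$, where the densities $\psi_j^\pm$ are smooth and $\psi_j^\pm\ll_d\Lambda^{(d-1)\delta_j}$. Both caps $C_j^\pm$ lie in the cap of radius $2\Lambda^{-\delta_j}$ centered at $(1,0,\dots,0)$. So $\psi_j^+-\psi_j^-$ is an atom multiplied by a constant depending only on $d$.

Let $\psi$ be the density of $\nu$, and let $\Omega_n(\theta)=\psi(\theta)-\psi(-\theta)$. This function is smooth and odd, and $T_{\Omega_n}=\pi H_\nu$ by (\ref{rot}). Let $f_n$ be the function (\ref{test}), with $K$ so large that $\|f_n\|_1\le2$ and (\ref{keyT}) holds for $\lambda=n^\gamma$. In view of (\ref{size}) and (\ref{lux}),
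\begin{equation}\label{norms}
\|\Omega_n\|_{H^1}\ll_d1\,,\qquad\|\Omega_n\|_{(a)}\ll_d(n\log n)^a\,,\qquad\|f_n\|_{(b)}\ll_d(n\log n)^b\,,
\end{equation}
while (\ref{keyT}) shows that
\begin{equation}\label{blow}
n^{-a'-b'}|T_{\Omega_n}f_n|\to\infty\quad\hbox{in measure on }Q\,,\qquad n\to\infty\,.
\end{equation}

\subsection{The category argument.}

Let $\mathcal X$ be the closure of the real smooth odd functions in the Banach space $H^1(S^{d-1})\cap L(\log\log L)^a$. Let $\mathcal Y$ be the closure of the non-negative functions from $C_c^\infty(Q)$ in $L(\log\log L)^b$. For $k\ge1$, consider two subsets of the complete metric space $\mathcal X\times\mathcal Y$. The set $\mathcal U_k$ consists of the pairs $(\Omega,f)$ with
$$
\big|\{x\in Q:\,\sup\nolimits_\varepsilon|T_\Omega^\varepsilon f(x)|>k\}\big|>1-1/k\,,
$$
the supremum being taken over rational $\varepsilon\in(0,1)$. The set $\mathcal V_k$ consists of the pairs $(\Omega,f)$ for which there is a real $h\in C_c^\infty(Q)$ with $\|h\|_1\le2$ and
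$$
|\{x\in Q:\,|T_\Omega h(x)|>k\}|>1-1/k\,.
$$

Both sets are open. Indeed, finitely many values of $\varepsilon$ suffice to show that a given pair belongs to $\mathcal U_k$; the measure of $\{|g|>k\}$ is lower semicontinuous under convergence of $g$ in measure; and
\begin{equation}\label{trunc}
\|T_\Omega^\varepsilon f\|_{L^1(Q)}\le\log(\sqrt d/\varepsilon)\,\|\Omega\|_1\|f\|_1\,,\qquad
\|T_\Omega h\|_2\le\tfrac\pi2\|\Omega\|_1\|h\|_2\,.
\end{equation}

Both sets are dense. Let $\Omega_0$ be smooth and odd, let $0\le f_0\in C_c^\infty(Q)$, and put
$$
\Omega=\Omega_0+n^{-a'}\Omega_n\,,\qquad f=f_0+n^{-b'}f_n\,.
$$
By (\ref{norms}), $(\Omega,f)\to(\Omega_0,f_0)$ as $n\to\infty$. We have
$$
T_\Omega f_n=T_{\Omega_0}f_n+n^{-a'}T_{\Omega_n}f_n\,,\qquad
T_\Omega f=T_\Omega f_0+n^{-b'}T_\Omega f_n\,.
$$
The functions $T_{\Omega_0}f_n$ are bounded in weak $L^1$, since singular integrals with smooth kernels are of weak type $(1,1)$ \cite{CZ1}. The functions $T_\Omega f_0$ are bounded in $L^2$. By (\ref{blow}), both $|T_\Omega f_n|$ and $|T_\Omega f|$ tend to infinity in measure on $Q$. As $f$ is smooth, $T_\Omega^\varepsilon f\to T_\Omega f$ pointwise. So $(\Omega,f)\in\mathcal U_k\cap\mathcal V_k$ for large $n$.

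By Baire's theorem, some pair $(\Omega,f)$ lies in all the sets $\mathcal U_k$ and $\mathcal V_k$. The sets $\mathcal V_k$ provide the functions $h_k$. The sets $\mathcal U_k$ give $\sup_\varepsilon|T_\Omega^\varepsilon f|=\infty$ almost everywhere on $Q$. The first bound in (\ref{trunc}), applied to $|\Omega|$, shows that for each $\varepsilon_0>0$ the supremum over $\varepsilon\ge\varepsilon_0$ is finite almost everywhere. This proves (\ref{divT}). $\Box$

\section{Proof of Theorem 2}

The schedule of Section~4 is not synchronous. To obtain a synchronous one, we arrange the directions as in a Cantor set.

\subsection{Choice of the frequencies.}

By induction on $l$, we choose distinct numbers $\alpha_j\in[0,1]$ ($j\in J_l$), numbers $\beta_i\in[0,1]$ and distinct integers $g_i\in[1,P_l]$ ($i\in I_l$), and a synchronous schedule, so that
\begin{equation}\label{speed}
\tfrac12\Lambda^{e(i,j)}\le\Lambda^{g_i}|\alpha_j-\beta_i|\le\Lambda^{e(i,j)}\,.
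\end{equation}
For $l=0$ take $\alpha=0$. To pass from $l$ to $l+1$, put $\kappa_0=P_l+2$, $\kappa_1=2P_l+4$, $o_k=1+(k-1)(5P_l+4)$, and
$$
\phi_0(x)=\Lambda^{-\kappa_0}x\,,\qquad\phi_1(x)=1-\Lambda^{-\kappa_1}x\,.
$$
Define $\alpha_{(s,j)}=\phi_s(\alpha_j)$, and
\begin{align*}
\beta_{(k,s,*)}&=\phi_s(\Lambda)\,,& g_{(k,s,*)}&=o_k+\kappa_s-1\,,\\
\beta_{(k,s,i)}&=\phi_s(\beta_i)\,,& g_{(k,s,i)}&=o_k+\kappa_s+g_i\,.
\end{align*}
In stage $k$ the numbers $g-o_k$ are: $P_l+1$; distinct numbers in $[P_l+3,2P_l+2]$; $2P_l+3$; and distinct numbers in $[2P_l+5,3P_l+4]$. Since $3P_l+4\le5P_l+3$, all the new $g$'s are distinct and lie in $[1,P_{l+1}]$.

Consider a direction $(s,j)$. For the variables $(k,s,*)$ and $(k,s,i)$, the middle expression in (\ref{speed}) equals, respectively,
$$
\Lambda^{o_k-1}(\Lambda-\alpha_j)\qquad\hbox{and}\qquad\Lambda^{o_k}\Lambda^{g_i}|\alpha_j-\beta_i|\,.
$$
So (\ref{speed}) holds with $e=o_k$ and $e=o_k+e(i,j)$. Next, $\phi_0$ maps $[0,\Lambda]$ into $[0,1/\Lambda]$, and $\phi_1$ maps it into $[1-1/\Lambda,1]$. So for the variables $(k,1-s,*)$ and $(k,1-s,i)$ we have $1/2\le|\alpha-\beta|\le1$, and (\ref{speed}) holds with $e=g>o_k+P_l$. These values of $e$ have the order required of a schedule and satisfy (\ref{sync}). The induction is complete.

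At the level $n$, put
$$
\xi_i=\Lambda^{g_i}(-\beta_i,1,0,\dots,0)\,,\qquad
\theta_j=(1+\alpha_j^2)^{-1/2}(1,\alpha_j,0,\dots,0)\,.
$$
As before, the $\xi_i$ are linearly independent over the rationals. Let $C_j$ be the cap of radius $\Lambda^{-P}$ centered at $\theta_j$. For $\theta\in C_j$ we have $|\xi_i\cdot(\theta-\theta_j)|\le2$. Together with (\ref{speed}) and $\Lambda^{e(i,j)}\ge\Lambda>100$, this shows that every $\theta\in C_j$ fits $j$.

\subsection{Lower bound for the maximal function.}

Let $\nu_j$ be arbitrary probability measures on $C_j$, let $\nu=2^{-n}\sum_j\nu_j$, and let
$$
A_\nu^rh(x)=\int\!\!\int_0^1h(x-r\rho\theta)\,w(\rho)\,d\rho\,d\nu(\theta)\,.
$$
We claim that, for all large $K$, the function (\ref{test}) satisfies
\begin{equation}\label{keyM}
\big|\{x\in Q:\,\sup_{0<r<1}A_\nu^rh(x)\le n/4\}\big|\ll1/n\,.
\end{equation}

If $\chi=1$ in the $1/K$-neighborhood of $x$, then (\ref{aver}), used with the radii $r=\Lambda^{-t-1/2}/K$, gives
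$$
\sup_{0<r<1}A_\nu^rh(x)\ge\max_{0\le t\le P}(\cE_t\Phi)(\iota(Kx))-1\,.
$$
For large $K$, the other points of $Q$ form a set of measure at most $2/n$. Since $n/4+2\le n/2$, Lemmas~1 and~3 and estimate (\ref{approx}) yield
$$
\Prob\big\{\max_t\cE_t\Phi\le n/4+1\big\}\le\frac2n+\sum_{t=0}^P\Prob\{|\cE_t(F-\Phi)|\ge1\}
\le\frac2n+\frac{P+1}{P^2}\le\frac3n\,.
$$
Now (\ref{keyM}) follows from Lemma~5.

\subsection{Summation over $n$.}

Let $w(\rho)=d\rho^{d-1}$, and let $n$ run over the powers of two, $n\ge8$. Take for $\nu_j$ the normalized surface measure on $C_j$. Let $\psi_n$ be the density of $\nu$, so that $\|\psi_n\|_1=1$ and $\psi_n\ll_d\Lambda^{dP}$. Let $f_n$ be a function (\ref{test}) which satisfies (\ref{keyM}) and $\|f_n\|_1\le2$. Choose $a'>a$ and $b'>b$ with $a'+b'<1$, and put
$$
\Omega=\sum_nn^{-a'}\psi_n\,,\qquad f=\sum_nn^{-b'}f_n\,.
$$
By (\ref{size}) and (\ref{lux}), these series converge in $L(\log\log L)^a$ and $L(\log\log L)^b$. In polar coordinates,
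$$
\frac1{r^d}\int_{|y|<r}\Omega(y/|y|)f(x-y)\,dy\ge\frac{n^{-a'-b'}}{d}\,A_\nu^rf_n(x)\,.
$$
By (\ref{keyM}) and the Borel--Cantelli lemma, the supremum of the LHS over $0<r<1$ is infinite for almost all $x\in Q$. For each $r_0>0$, the supremum over $r_0\le r<1$ is majorized by a convolution of two integrable functions, and so is finite almost everywhere. This proves (\ref{divM}). $\Box$

\subsection{Proof of Corollary 2.}

Keep the same $w$ and the same values of $n$. Let $U_n$ be a union of disjoint caps of equal radii, centered at the points $\theta_j$ and contained in the $C_j$. Define $\varrho_n$ by the condition that the set
$$
S_n=\{t\theta:\,\theta\in U_n,\ 0<t<\varrho_n\}
$$
has volume $n^{-1/4}$. We take the caps so small that $\varrho_n\ge n$. Let $\nu$ be the normalized surface measure on $U_n$, and let $f_n$ be a function (\ref{test}) which satisfies $\|f_n\|_1\le2$ and (\ref{keyM}) for this $\nu$.

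Let $S$ be the union of the open unit ball and all the sets $S_n$, and let $f=\sum_nn^{-1/4}f_n$. Then $|S|<\infty$, $f\in L^1$, and
$$
\frac1{|rS|}\int_{rS}f(x-y)\,dy\ge\frac{n^{-1/2}}{|S|}\,A_\nu^{r\varrho_n}f_n(x)\,.
$$
For almost every $x\in Q$ and all large $n$, the RHS exceeds $\sqrt n/(4|S|)$ for some $r<1/n$. $\Box$

\section{Proof of Theorem 3}

For (i), let $N=2^{n+1}$, and in Section~4.2 take for $\nu_j^\pm$ the unit masses at $\theta_j^\pm$. Since $H_{-\theta}=-H_\theta$, the operator $H_\nu$ is $T_N$ for the $N$ directions $\theta_j^+$ and $-\theta_j^-$. Apply (\ref{keyT}) with $\lambda=c_0\sqrt n$, where $c_0>0$ is a small absolute constant. We get a function $h$ with $\|h\|_1\le2$ such that $|T_Nh|>c_0\sqrt n$ on a set of measure at least $1/2$. Hence $\|T_N\|_w\ge c_0\sqrt n/4$.

For (ii), let $N=2^n$, and in Section~5.2 take $w=1$ and the unit masses at $\theta_j$. By (\ref{keyM}), for large $n$ there is a function $h$ with $\|h\|_1\le2$ such that $M_Nh>n/4$ on a set of measure at least $1/2$. Hence $\|M_N\|_w\ge n/16$. $\Box$

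\end{document}
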